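\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cR{\mathcal{R}}
\allowdisplaybreaks

\begin{document}
\title[On collapse for the radial Keller--Segel system]{On collapse for the 2D radial fully parabolic Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the planar Keller--Segel system
\[
\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\qquad \tau\partial_tv=\Delta v-\alpha v+u,\qquad \tau>0,\ \alpha\ge0 .
\]
We show that every such solution with $u\ge0$ which blows up at a finite time $T$ concentrates exactly the mass $8\pi$, in the shape of the stationary state, at the scale
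\[
\lambda(t)=2e^{\tau-1-\frac\gamma2}\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}}\,(1+o_{t\to T}(1)),
\]
where $\gamma$ is Euler's constant. Thus the mechanism found by Herrero and Vel\'azquez in 1997 for particular data is the only radial one. The proof treats the aggregate as a melting ball of ice, and adapts the spectral approach to the Stefan problem of \cite{HR,Z} to arbitrary data.
\end{abstract}
\maketitle

\section{Introduction}

The Keller--Segel system \cite{KS} models cells of density $u\ge 0$ which diffuse and climb the gradient of a chemical $v$ that they produce. In a planar domain it reads
\begin{equation}\label{KS}
\left\{\begin{aligned}
&\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\\
&\tau\partial_tv=\Delta v-\alpha v+u,
\end{aligned}\right.
\end{equation}
with $\tau>0$ and $\alpha\ge0$. Two elementary facts will be used throughout.
\begin{itemize}
\item Scaling: $(\rho^2u,v)(\rho x,\rho^2t)$ solves \eqref{KS} with $\rho^2\alpha$ in place of $\alpha$.
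\item Stationary state: for $\alpha=0$ the pair $(\mathcal U,\log\mathcal U)$ is a solution, where
\[
\mathcal U(x)=\frac8{(1+|x|^2)^2},\qquad\int_{\RR^2}\mathcal U=8\pi .
\]
\end{itemize}

Nanjundiah \cite{Na} and Childress and Percus \cite{CP} predicted that a large population collapses to a point in finite time. For radial solutions of the Neumann problem in a disc, a mass below $8\pi$ gives global existence \cite{NSY}. A solution which blows up does so only at the origin, where it forms a Dirac mass of size at least $8\pi$ \cite{NSS}. Mizoguchi proved that the blow-up is of type II \cite{M1}, and that it occurs for large classes of radial data in the plane \cite{M2}.

A precise description has been available only for solutions built for the purpose. Herrero and Vel\'azquez \cite{HV} constructed a radial solution which concentrates $\mathcal U$. Schweyer \cite{Sch} constructed a stable regime with concentration scale
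\[
\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}+O(1)} .
\]
How far this mechanism represents general blow-up is still described as widely open by Heihoff and Winkler \cite{HW}. To our knowledge even the size of the Dirac mass, the quantisation problem discussed in \cite{Su}, had not been determined for general radial solutions of \eqref{KS}.

More is known for the parabolic--elliptic simplification $\tau=0$. Stable blow-up was obtained by Rapha\"el and Schweyer \cite{RS}, and with the sharp constant by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN}. The radial classification is due to Mizoguchi \cite{M3}; see also Buseghin and Collot \cite{BC}. In that case the partial mass solves a scalar parabolic equation, so that comparison and intersection arguments apply, and the second moment obeys a closed identity. These tools are lost when $\tau>0$.

Our starting point is the analysis of melting in the Stefan problem by Zhang \cite{Z} in three dimensions, which follows that of Had\v zi\'c and Rapha\"el \cite{HR} in two. There, in self-similar variables, the ice is a small Dirichlet hole for the harmonic oscillator. The hole lifts the lowest eigenvalue slightly, and the Stefan condition ties its radius to the amplitude of the lowest mode. These two facts close an ODE for the radius. A formal resemblance between melting and chemotactic collapse was pointed out by Vel\'azquez \cite{V}. We use it to classify all radial singularities of \eqref{KS}.

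\begin{theorem}[Collapse dynamics]\label{th}
Let $\tau>0$, $\alpha\ge0$ and $0<R,T<\infty$. Let $(u,v)$ be a smooth radial solution of \eqref{KS} in $B_R\times(0,T)$ with $u\ge0$ and
\begin{equation}\label{L1}
\sup_{0<t<T}\int_{B_R}(u+|v|)\,dx<\infty .
\end{equation}
Assume that $u$ is unbounded in $B_{R/2}\times(T/2,T)$. Then the following hold.
\begin{itemize}
\item Mass quantisation: there is $u^*\in L^1(B_R)$ such that, in the sense of distributions,
\begin{equation}\label{th1}
u(t)\rightharpoonup8\pi\delta_0+u^*\quad\text{as }t\to T .
\end{equation}
\item Rate and profile: with $\gamma$ Euler's constant and
\begin{equation}\label{th2}
\lambda_*(t)=2e^{\tau-1-\frac\gamma2}\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}},
\end{equation}
we have
\begin{equation}\label{th3}
\lim_{t\to T}\ \sup_{|x|\le R/2}\Big|\lambda_*(t)^2u(x,t)-\m�thcal U\Big(\frac{x}{\lambda_*(t)}\Big)\Big|=0 .
\end{equation}
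\item Mass left around the aggregate:
\begin{equation}\label{th4}
\int_{B_r}u^*\,dx=16\pi e^{2\tau-2-\gamma}\sqrt{|\log r|}\;e^{-2\sqrt{|\log r|}}\,(1+o_{r\to0}(1)).
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
The statement is local. Condition \eqref{L1} holds for the Neumann problem in a disc and for the Cauchy problem with integrable data. Nothing is assumed about the size of the mass, monotonicity in $r$, or closeness to $\mathcal U$. In particular, every radial solution of the Neumann problem which blows up at $T<\infty$ satisfies
\[
\|u(t)\|_{L^\infty}=2e^{2+\gamma-2\tau}\,\frac{e^{\sqrt{2|\log(T-t)|}}}{T-t}\,(1+o(1)).
\]
\end{remark}

\begin{remark}
Putting $\tau=0$ in \eqref{th2} gives the constant of \cite{CGMN}. The delay of the chemical therefore multiplies the scale by exactly $e^\tau$. This also identifies the $O(1)$ term in \cite{Sch}. There is no analogue of the excited regimes of \cite{HR,Z}, because $u$ is positive.
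\end{remark}

\begin{remark}
Radial symmetry is used throughout. We do not treat nonradial solutions.
\end{remark}

We outline the proof. The approximations in this outline are motivation only.

(i). \emph{Spectral analysis.} Let $m=\int_0^ru\,r'dr'$ and $P=rm_r-2m+m^2/2$. If the chemical reacts instantly, then $P_r=rm_t$ and $P_t=P_{rr}+\frac{m-3}rP_r$. Outside a core of radius $\lambda$ we have $m\approx4$. So $P$ behaves like a planar temperature which vanishes on the core and obeys the Stefan condition $rP_r\approx-4(\lambda^2)_t$. Write $2A$ for its Gaussian mean, $s=|\log(T-t)|$ and $b=\lambda^2/(T-t)$. The eigenvalue shift and the Stefan condition then amount to
\[
A_s\approx-b,\qquad A\approx b\log(1/b).
\]
We obtain these relations from three explicit eigenfunctions of the unperturbed operator, by computing the flux through the hole.

(ii). \emph{Initialisation.} The papers \cite{HR,Z} start from prepared data, whereas we must show that every solution enters the perturbative regime. We bound the free energy from below by its dissipation, a strategy introduced by Winkler \cite{W} to prove blow-up. Our bound is logarithmic. Combined with a parabolic rescaling in the spirit of \cite{Su,M1}, it gives \eqref{th1}.

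(iii). \emph{Modulation and energy estimates.} All errors are controlled by the dissipation, after a correction of the modulation parameters of the kind used in \cite{RS,KM}. The correction produces the factor $e^\tau$. A local energy inequality bounds the dissipation by the size of the leading modes. A dichotomy similar to that of \cite{MZ} then shows that the neutral mode $A$ dominates.

\medskip
\noindent\textbf{Notations.} By the strong maximum principle, a rescaling and a time translation, we may assume that $T=0$ and that the solution is defined, with $u>0$, on $B_{100}\times[-10^4,0)$. This adds constants to the logarithms in \eqref{th2} and \eqref{th4}, which does not affect the statement. We write
\[
r=|x|,\qquad\sigma=-t=e^{-s},\qquad y=r/\sqrt\sigma,\qquad z=y^2/4 .
\]
Integrals in $r$ are over $(0,1)$ unless limits are shown. The symbol $\partial$ stands for any of the operators $(r\partial_r)^i(r^2\partial_t)^j$ with $i,j\ge0$. Constants may depend on the solution and on $\partial$. The notation $f\sim g$ means $f/g\to1$.

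Section 2 introduces the variables and the eigenfunctions. Section 3 proves mass quantisation and defines the modulation parameters. Their equations are derived in Section 4, and the dissipation is estimated in Section 5. Section 6 completes the proof. The appendices contain the coercivity and interior estimates.

\section{Spectral analysis outside the core}

\subsection{Partial mass variables}
Set
\[
m=\int_0^ru\,r'dr',\qquad n=-rv_r,\qquad k=m-n,\qquad U=r^2u=rm_r .
\]
The function $m$ is bounded and strictly increasing in $r$, and \eqref{KS} becomes
\begin{equation}\label{meq}
m_t=ru_r+nu=m_{rr}+\frac{n-1}rm_r,\qquad k_r=r(\tau v_t+\alpha v).
\end{equation}
The next two lemmas are proved in Appendix B.

\begin{lemma}[Interior estimates]\label{int}
Let $a\in\{0,4\}$ and
\[
S_a(\rho,t)=\sup\{r'|m(r',t')-a|:\ r'\le\rho,\ t-\rho^2\le t'\le t\}.
\]
For $0<r\le2$ and $-1\le t<0$,
\begin{align}
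|\partial(m-a)|(r,t)&\lesssim\sup_{[r/2,2r]\times[t-r^2,t]}|m-a|,\label{int1}\\
|\partial(n-a)|(r,t)&\lesssim r+|t|+r\int_r^2S_a(\rho,t)\frac{d\rho}{\rho^3}.\label{int2}
\end{align}
In particular $|\partial m|+|\partial n|\lesssim1$ and $|v|\lesssim1+|\log r|$. Away from the origin the solution extends smoothly to $t=0$, with $u>0$.
\end{lemma}

Define $\ell(t)$ by $\ell(t)^{-2}=\max_{\bar B_1\times[-1,t]}u$, so that $\ell(t)\to0$. We call $t$ a \emph{record time} if this maximum is attained at time $t$. Record times accumulate at $0$.

\begin{lemma}[Concentration]\label{conc}
The functions $\ell(t)^2u(\ell(t)x,t)$ are locally equicontinuous in $x$ as $t\to0$. There are $c,C>0$ such that $m(C\ell(t),t)\ge c$ at all record times close to $0$.
\end{lemma}

Let $Q(\mu)=\mu(4-\mu)/2$. The stationary density $\lambda^{-2}\mathcal U(x/\lambda)$ corresponds to
\[
m_\lambda=\frac{4r^2}{\lambda^2+r^2},\qquad U_\lambda=Q(m_\lambda)=\frac{8\lambda^2r^2}{(\lambda^2+r^2)^2}.
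\]
We introduce the temperature, the second moment and the dissipation:
\[
P=U-Q(m),\qquad I(r)=\int_0^ru\,r'^3dr',\qquad
\cD=1+\int\Big(\frac{m_t^2}{ru}+rv_t^2\Big)dr .
\]
The renormalised dissipation is $D=\sigma\cD$, so that $\cD\,dt=D\,ds$. By \eqref{meq}, $P_r=r(m_t+ku)$. Since $v$ is bounded in $L^2(B_1)$, the Cauchy--Schwarz inequality gives, for $r\le1$,
\begin{equation}\label{CS}
|k|\lesssim r\sqrt\cD,\qquad|P|\lesssim\sqrt{\cD I(r)}\lesssim r\sqrt\cD,\qquad\int|m_t|\,dr\lesssim\sqrt\cD .
\end{equation}
As $U>0$, the negative part of $Q(m)$ satisfies
\begin{equation}\label{Qm}
2(m-4)_+\le Q(m)_-\le|P|\lesssim r\sqrt\cD .
\end{equation}

For fixed $\rho\le1$ the local free energy is
\[
\cE_\rho(t)=\int_0^\rho\Big(U\log U-U+Q(m)+\frac{k^2}2\Big)\frac{dr}r .
\]
We differentiate it, write $U_t=rm_{rt}$ and $k_t=m_t+rv_{rt}$, and integrate by parts. With \eqref{meq} this gives
\begin{equation}\label{EI}
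\frac{d\cE_\rho}{dt}+\int_0^\rho\Big(\frac{m_t^2}{ru}+\tau rv_t^2\Big)dr
=\big(m_t\log U+kv_t\big)\big|_{r=\rho}-\alpha\int_0^\rho vv_t\,r\,dr .
\end{equation}

\subsection{Eigenfunctions of the outer operator}
Outside the core $n$ is close to $4$, and the adjoint of the equation for $u$ is close to
\[
\mathcal L=\partial_t+\partial_r^2-\frac3r\partial_r .
\]
Precisely, for a radial $C^2$ function $\psi$, two integrations by parts give
\begin{equation}\label{dual}
\frac d{dt}\int u\psi\,r\,dr=\int u\,\mathcal L\psi\,r\,dr+\int(4-n)u\,\psi_r\,dr+\big(m_t\psi-u\psi_r\big)\big|_{r=1}.
\end{equation}
The second term on the right is the flux through the hole.

\begin{lemma}[The first three modes]\label{modes}
Let $t_1\le0$, $\theta=t_1-t>0$ and $\zeta=r^2/4\theta$. The functions
\[
\psi_0=\theta e^{-\zeta},\qquad\psi_1=(1+\zeta)e^{-\zeta},\qquad\psi_2=\theta^{-1}\zeta^2e^{-\zeta}
\]
solve $\mathcal L\psi_j=0$, and
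\[
\partial_r\psi_0=-\frac r2e^{-\zeta},\qquad\partial_r\psi_1=-\frac{r^3}{8\theta^2}e^{-\zeta},\qquad
\partial_r\psi_2=\frac{r^3}{4\theta^3}\Big(1-\frac\zeta2\Big)e^{-\zeta}.
\]
\end{lemma}

\begin{proof}
Both $\partial_\theta\psi_0$ and $(\partial_r^2-\frac3r\partial_r)\psi_0$ equal $(1+\zeta)e^{-\zeta}$. Moreover $\psi_j=\partial_\theta^j\psi_0$.
\end{proof}

For $t_1=0$ these are the unstable, the neutral and the first stable mode in self-similar variables.

\section{Renormalised quantities and initialisation}

\begin{proposition}[Mass quantisation]\label{quant}
The number $m_*=\lim_{r\to0}m(r,0)$ equals $4$. For every $y>0$ we have $m(y\sqrt\sigma,t)\to4$ as $t\to0$. Moreover
\begin{equation}\label{rough}
\int_0^sD\,ds'\lesssim1+s .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Parabolic rescaling.} By Lemma \ref{int}, the functions $(m,n)(\rho r,\rho^2t)$ are precompact in $C^\infty_{loc}((0,\infty)\times(-\infty,0])$ as $\rho\to0$. Any limit has $m(\cdot,0)\equiv m_*$. Its density $m_r/r$ is a nonnegative solution of a linear parabolic equation which vanishes at $t=0$. By the strong maximum principle it vanishes identically, and then $m_t=0$ by \eqref{meq}. Hence $m(y\sqrt\sigma,t)\to m_*$ for all $y>0$. Lemma \ref{conc} gives $m_*>0$.

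\emph{Step 2. Proof of \eqref{rough}.} The boundary terms in \eqref{EI} are bounded for $\rho=1$, so $\frac d{dt}\cE_1\le C-c\cD$. On the other hand, \eqref{A2} and \eqref{Qm} give
\[
\cE_1\ge-C-C\int\min(1,r\sqrt\cD)\frac{dr}r\ge-C-C\log\cD .
\]
Thus $G(t)=\int_{-1}^t\cD$ satisfies $G\le C+C\log G'$, that is, $G'\ge ce^{cG}$. Integrating $(e^{-cG})'\le-c^2$ over $(t,0)$ gives $e^{-cG(t)}\ge c^2\sigma$, which is \eqref{rough}.

\emph{Step 3. The value of $m_*$.} Suppose $m_*>4$. Using \eqref{Qm} at $r=y\sqrt\sigma$, we get $\liminf_{s\to\infty} D\ge c/y^2$ for every $y>0$. So $D\to\infty$, contradicting \eqref{rough}.

Suppose $m_*<4$. Then $m(r_0,t)<4$ for some $r_0>0$ and all $t$ near $0$, so $\int Q(m)_-\,dr/r$ stays bounded. Since $Q(m_*)>0$, Fatou's lemma gives $\int Q(m)_+\,dr/r\to\infty$. By \eqref{A2}, $\cE_1\to+\infty$. This contradicts $\frac d{dt}\cE_1\le C$.
\end{proof}

We now define the coefficients
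\[
A=\int u\,(1+z)e^{-z}r\,dr-4,\qquad E=\int u\,e^{-z}r\,dr-4,
\]
\[
B_h=\int u\,ze^{-z/h}r\,dr\quad(0<h\le1),\qquad B=B_1=A-E>0 .
\]
By Proposition \ref{quant}, $N=|A|+B$ tends to $0$ as $s\to\infty$. We do not yet know that $N$ varies slowly, so we work with an envelope. Fix
\[
\delta=\tfrac1{100},\qquad\kappa=1+\delta,\qquad\nu=\kappa(1-2\delta)<1,\qquad\omega(x)=\min(e^{-\kappa x},e^{\delta x}),
\]
and set
\[
N^*(s)=\max_{s'\ge0}N(s')\,\omega(s-s'),\qquad\Theta=(N^*)^{1-2\delta}.
\]
Then $N\le N^*\to0$. Since $\omega(x+x')\ge\omega(x)\omega(x')$ and $N(0)>0$,
\begin{equation}\label{env}
N^*(s')\,\omega(s-s')\le N^*(s),\qquad N^*\gtrsim\sigma^\kappa,\qquad\Theta\gtrsim\sigma^\nu .
\end{equation}

\begin{lemma}[Outer bounds]\label{outer}
For $s\ge0$ and $0<r\le1$,
\begin{gather}
|\partial(m-4)|\lesssim N^*(y^{-2}+y^{2\kappa}),\label{o1}\\
I(\sqrt\sigma)\lesssim\sigma N^*,\qquad I(r)\lesssim\sigma\Theta(1+y)^4 .\label{o2}
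\end{gather}
For every $\eta>0$ and $y\ge\eta$,
\begin{equation}\label{o3}
|\partial(m-4)|+|\partial(n-4)|^2+r^4v_t^2\le C_\eta\Theta y^{2\nu}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|(1+z)e^{-z}-\mathbf 1_{z\le1/4}|\lesssim ze^{-z}$, so $|m(\sqrt\sigma,t)-4|\lesssim N$. Also $I(r)\le C(y_0)\sigma B$ for $y\le y_0$. Hence $|m-4|\le C(y_0)Ny^{-2}$ for $y\le y_0$.

Since $n$ is bounded, we can fix $C_0$ large and $y_0^2=2C_0$ so that
\[
\Phi=r^{2\kappa}-C_0|t|r^{2\kappa-2}
\]
is a supersolution of the linear equation \eqref{meq} for $m$ in $\{y\ge y_0\}$. There $\frac12r^{2\kappa}\le\Phi\le r^{2\kappa}$. Fix $s$. By \eqref{env}, at all earlier times we have $|m-4|\le CN^*(s)e^{\kappa s}\Phi$ on $\{y=y_0\}$ and on $\{r=1\}$. The maximum principle gives \eqref{o1} without derivatives. By \eqref{env} this bound also holds, trivially, when $1\le r\le4$ or $-2\le s\le0$. The derivatives follow from \eqref{int1} and \eqref{env}.

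As $\partial m$ is bounded, we may raise \eqref{o1} to the power $1-2\delta$ when $y\ge1$. This gives
\begin{equation}\label{o4}
|\partial(m-4)|\lesssim\Theta(y^{-2}+y^{2\nu}).
\end{equation}
For $y\ge1$ we have $I(r)\le I(\sqrt\sigma)+r^2(m(r)-m(\sqrt\sigma))$, and \eqref{o2} follows.

Next let $\rho\ge\sqrt\sigma$ and $\Theta_\rho=\Theta(s)(\rho^2/\sigma)^\nu$. On the set defining $S_4(\rho,t)$, \eqref{o4} and \eqref{env} give
\[
|m-4|\lesssim\min(1,\Theta_\rho\rho^2/r'^2)\le\sqrt{\Theta_\rho}\,\rho/r' .
\]
So $S_4(\rho,t)\lesssim\rho\sqrt{\Theta_\rho}$. For smaller $\rho$ we use that $S_4$ is monotone. Since $\nu<1$, \eqref{int2} yields $|\partial(n-4)|\le C_\eta\sqrt\Theta\,y^\nu$ for $y\ge\eta$. The bound on $v_t$ follows from $\tau v_t=k_r/r-\alpha v$.
\end{proof}

Choose $s_0$ such that $m(\sqrt\sigma,t)>3$ and $N^*\le\frac12$ for $s\ge s_0$. Let $\mathsf r(\cdot,t)$ be the inverse function of $m(\cdot,t)$. We define the radius of the core by
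\begin{equation}\label{lam}
\lambda(t)=\frac{\int_1^3\mathsf r(\mu,t)\,d\mu}{\int_1^3\sqrt{\mu/(4-\mu)}\,d\mu},\qquad b=\frac{\lambda^2}\sigma .
\end{equation}
Then $\lambda^2\lesssim I(\sqrt\sigma)$. Since $\mathsf r_t\,d\mu=-m_t\,dr$, \eqref{CS} and \eqref{o2} give
\begin{equation}\label{lam2}
b\lesssim N^*\le\Theta,\qquad|\lambda_t|\lesssim\sqrt\cD,\qquad|(\lambda^2)_t|\lesssim\sqrt{bD}.
\end{equation}
Lemma \ref{coer} with $\rho=\max(r,\sqrt\sigma)$, together with \eqref{CS} and \eqref{o2}, gives
\begin{equation}\label{prof}
|m-m_\lambda|+|U-U_\lambda|\lesssim\sqrt{D\Theta}\,(1+y)^2,\qquad|k|\lesssim\sqrt D\,y .
\end{equation}

The main step towards Theorem \ref{th} is the following relation between the neutral mode and the size of the hole.

\begin{proposition}[Domination of the neutral mode]\label{main}
As $s\to\infty$ we have $N^*\sim2A$, and $A(s+x)\sim A(s)$ uniformly for $|x|\le1$. If $\bar b$ denotes the small positive root of
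\begin{equation}\label{bbar}
A=\bar b\Big(\log\frac4{\bar b}+2\tau-1-\gamma\Big),
\end{equation}
then $b=\bar b\,\big(1+o(|\log A|^{-1})\big)$.
\end{proposition}

\section{Modulation equations}

From now on $s\ge s_0$. We put
\[
W=4-m_\lambda=\frac{4\lambda^2}{\lambda^2+r^2}\le\frac{2\lambda}r,\qquad\cR=\Theta^{1/4}(D+\Theta).
\]
Note that $\Theta^{3/4}\sqrt D\le\cR$. Boundary terms at $r=1$ which carry a Gaussian factor are $O(e^{-c/\sigma})$. By \eqref{env} they are smaller than any power of $\Theta$, and we absorb them without comment.

\begin{lemma}[Flux through the hole]\label{flux}
Let $|f(\zeta)|\lesssim e^{-\zeta/2}$ and $|f(\zeta)-1|\lesssim\sqrt\zeta$. For $0<\theta\le\sigma$,
\[
\int(4-n)\,u\,r^3f\Big(\frac{r^2}{4\theta}\Big)dr=8\lambda^2+O\Big(\sigma\sqrt{\frac\sigma\theta}\;\cR\Big).
\]
\end{lemma}

\begin{proof}
Write
\[
(4-n)U=WU_\lambda+kU+(m_\lambda-m)U+W(U-U_\lambda)
\]
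and integrate against $f\,r\,dr$, noting that $|f|\lesssim e^{-z/2}$. We have $\int_0^\infty WU_\lambda\,r\,dr=8\lambda^2$. Inserting $f$ and restricting to $r<1$ changes this by $O(\lambda^3/\sqrt\theta)$. By \eqref{prof} and \eqref{o2}, the next two terms contribute $O(\sigma\Theta\sqrt D)$. The last one contributes $O(\lambda\sqrt\sigma\sqrt{D\Theta})$, which is also $O(\sigma\Theta\sqrt D)$.
\end{proof}

\begin{lemma}[The neutral and unstable modes]\label{mod}
There is a function $Y(t)$ with $|Y|\lesssim\sigma\Theta^{3/4}\sqrt D$ such that
\begin{gather}
A_s=-b+O(\cR),\label{modA}\\
\frac d{dt}\Big(\sigma E-2\tau\lambda^2+\frac\tau2Y\Big)=b+O(\cR).\label{modE}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1. Projection on the modes.} Take $t_1=0$ in Lemma \ref{modes}. Then \eqref{dual} for $\psi_1$ and Lemma \ref{flux} give \eqref{modA}. For $\psi_0$ we write $4-n=(4-m)+k$ and use
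\[
\int(4-m)m_re^{-z}dr=8-\frac1{4\sigma}\int(4-m)^2e^{-z}r\,dr+O(\cR).
\]
Since $\int u\psi_0\,r\,dr=\sigma(E+4)$, the constants cancel, and
\[
\frac d{dt}(\sigma E)=\frac1{8\sigma}\int(4-m)^2e^{-z}r\,dr-\frac K2+O(\cR),\qquad K=\int kUe^{-z}\frac{dr}r .
\]
We have $\int_0^\infty W^2r\,dr=8\lambda^2$. By \eqref{prof}, the first term on the right is therefore $b+O(b^{3/2}+\sqrt{bD\Theta}+D\Theta)$. Thus
\begin{equation}\label{E1}
\frac d{dt}(\sigma E)=b-\frac K2+O(\cR).
\end{equation}

\emph{Step 2. The delay term.} By \eqref{prof}, replacing $U$ by $U_\lambda=-rW_r$ changes $K$ by $O(D\sqrt\Theta)$. We then integrate by parts. The term in which the derivative falls on $e^{-z}$ is $O(b\sqrt D)$. In the other term we use $k_r=r(\tau v_t+\alpha v)$ and
\[
\int|v|We^{-z}r\,dr\lesssim\lambda\sqrt\sigma\,(1+s)=\sqrt b\,\sigma(1+s)\lesssim\Theta^{3/2}.
\]
Hence
\begin{equation}\label{K1}
K=\tau\int v_tWe^{-z}r\,dr+O(\cR).
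\end{equation}

\emph{Step 3. The correction.} Let $w=2\lambda^2\log(1+r^2/\lambda^2)$. Then
\[
w_r=rW,\qquad w+\lambda|\partial_\lambda w|\lesssim\lambda^{3/2}r^{1/2}.
\]
Define
\[
Y=\int(n-m_\lambda)\,we^{-z}\frac{dr}r .
\]
By \eqref{prof}, $|n-m_\lambda|\lesssim\sqrt D(1+y)^2$, which gives the stated bound on $Y$. The derivative $Y_t$ is the sum of three terms. Since $n_t=-rv_{rt}$, an integration by parts and the Cauchy--Schwarz inequality give
\[
\int n_twe^{-z}\frac{dr}r=\int v_tWe^{-z}r\,dr+O(b^{3/4}\sqrt D)+O(\cR).
\]
Since $\int_0^\infty(1+\xi)^{-2}\log(1+\xi)\,d\xi=1$, we get from \eqref{lam2}
\[
-\int\partial_tm_\lambda\,we^{-z}\frac{dr}r=(\lambda^2)_t\big(4+O(\sqrt b)\big)=4(\lambda^2)_t+O(b\sqrt D).
\]
Finally, again by \eqref{lam2},
\[
\Big|\int(n-m_\lambda)\,\partial_t(we^{-z})\frac{dr}r\Big|\lesssim b^{1/4}D+b^{3/4}\sqrt D .
\]
With \eqref{K1} this gives $K=\tau Y_t-4\tau(\lambda^2)_t+O(\cR)$. Inserting this into \eqref{E1} proves \eqref{modE}.
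\end{proof}

It remains to express $B$ in terms of $b$. For small $h$ the moment $B_h$ is determined by the core, and the rest is determined by the stable mode. Let
\[
F(x)=\int_0^\infty\frac{\xi e^{-x\xi}}{(1+\xi)^2}\,d\xi .
\]
This function is decreasing, and $F(x)+|xF'(x)|\lesssim\log(2+1/x)$. Writing $\xi=(1+\xi)-1$ and expanding the exponential integral gives
\begin{equation}\label{F}
F(x)=-\log x-\gamma-1+O(\sqrt x)\quad\text{as }x\to0 .
\end{equation}

\begin{lemma}[The second moment]\label{mom}
Uniformly in $0<h\le1$ and $s\ge s_0+1$,
\begin{gather}
|B_h-bF(b/4h)|\lesssim h\big(\sqrt{D\Theta}+\Theta\big),\label{B1}\\
|\partial_sB_h|+|\partial_s(bF(b/4h))|+|E_s|+|b_s|\lesssim\sqrt{D\Theta}+\Theta .\label{B2}
\end{gather}
Moreover, with $s_\xi=s-\log(1+\xi)$ and $\xi_0=e^{s-s_0}-1$,
\begin{equation}\label{B3}
\partial_hB_h=\int_0^{\xi_0}\frac{2h(1+\xi)}{(h+\xi)^3}\,b(s_\xi)\,d\xi
+O\Big(\sigma+h^{-5/2}\int_{s_0}^se^{s'-s}\cR(s')\,ds'\Big).
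\end{equation}
\end{lemma}

\begin{proof}
We have $bF(b/4h)=\int_0^\infty U_\lambda ze^{-z/h}dr/r$, so \eqref{B1} follows from \eqref{prof}.

Let $f(z)$ be $e^{-z}$ or $ze^{-z/h}$, so that $|f|+|f'|\lesssim e^{-z/2}$. Up to a boundary term,
\[
\partial_s\int uf(z)\,r\,dr=-\frac12\int m_tf'(z)\,r\,dr+\int u\,zf'(z)\,r\,dr .
\]
By the Cauchy--Schwarz inequality and \eqref{o2}, this is $O(\sqrt{D\Theta}+\Theta)$. The other two terms in \eqref{B2} are estimated using $b_s=b+(\lambda^2)_t$, \eqref{lam2} and $b\log^2(2+1/b)\lesssim\Theta$.

For \eqref{B3}, take $t_1=t+\sigma h\le0$ in Lemma \ref{modes}. Then $\partial_hB_h=\sigma h\int u\psi_2\,r\,dr$ at time $t$. Integrate \eqref{dual} from $t_0=-e^{-s_0}$ to $t$. The initial term and the boundary term are $O(1)$. At the time $t'=t-\sigma\xi$ we have $|t'|=\sigma(1+\xi)$ and $\theta=\sigma(h+\xi)$, so $h|t'|\le\theta\le|t'|$. Lemma \ref{flux} gives
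\[
\partial_hB_h=O(\sigma)+\int_0^{\xi_0}\frac{2h(1+\xi)}{(h+\xi)^3}\Big(b(s_\xi)+O\big(h^{-1/2}\cR(s_\xi)\big)\Big)d\xi .
\]
In the error term we use $h+\xi\ge h(1+\xi)$ and change variables.
\end{proof}

\section{Energy estimates}

\begin{proposition}[Control of the dissipation]\label{energy}
For $s\ge s_0$,
\begin{equation}\label{en}
\int_s^{s+1}D\,ds'\lesssim\Theta(s),\qquad\text{and hence}\qquad\int_s^{s+1}\cR\,ds'\lesssim\Theta(s)^{5/4}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $s\ge s_0+1$ and $\rho=\eta e^{-s/2}$, where $0<\eta<1/e$ will be chosen below. We work on the interval $[s-1,s+2]$, on which $\sigma$, $N^*$ and $\Theta$ change by bounded factors. In Steps 1--3, only constants written $C_\eta$ depend on $\eta$.

\emph{Step 1. Outer region and boundary terms.} Suppose that $U+|(r\partial_r)^2U|\le H$ on $[r/2,2r]$. Since $U\ge0$, Taylor's formula gives $|rU_r|\lesssim\sqrt{HU}$ at $r$. Therefore
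\[
|r^2m_t|=|rU_r+(n-2)U|\lesssim\sqrt{HU}.
\]
By \eqref{o3} we may take $H=C_\eta\Theta y^{2\nu}$ for $r\ge\rho$. As $\nu<1$, we obtain
\begin{equation}\label{en1}
\sigma+\sigma\int_\rho^1\Big(\frac{m_t^2}{ru}+rv_t^2\Big)dr\le C_\eta\Theta .
\end{equation}
By \eqref{o1} we may take $H=C_\eta N^*$ at $r=\rho$. With \eqref{o3}, this gives
\begin{equation}\label{en2}
\sigma\big(|m_t\log U|+|kv_t|\big)\big|_{r=\rho}\le C_\eta\big(N^*|\log N^*|+\Theta\big)\le C_\eta\Theta .
\end{equation}

\emph{Step 2. Size of the local free energy.} By \eqref{CS} and \eqref{o2}, on $(0,\rho)$ we have
\[
|P|\le C\sqrt D\min(y,\sqrt{N^*})\le\Pi:=C\sqrt{N^*(D+N^*)} .
\]
Hence
\[
\Pi\log(2+1/\Pi)+\int_0^\rho|P|\frac{dr}r\lesssim\Pi|\log N^*|\le\eta^2D+C_\eta\Theta .
\]
Also $\int_0^\rho k^2dr/r\le C\eta^2D$ and $|m(\rho)-4|\le C_\eta N^*$. So \eqref{A3} gives
\begin{equation}\label{en3}
\Big|\cE_\rho-\int_0^4\log Q(\mu)\,d\mu\Big|\le C\eta^2D+C_\eta\Theta .
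\end{equation}

\emph{Step 3. Integration.} The last term of \eqref{EI} is at most $\frac\tau2\int_0^\rho rv_t^2dr+C$. Integrate \eqref{EI} between $s_1\in[s-1,s]$ and $s_2\in[s+1,s+2]$, use \eqref{en1}--\eqref{en3}, and average over $s_1$ and $s_2$. For $d(s)=\int_s^{s+1}D$ we find
\[
d(s)\le C\eta^2\big(d(s-1)+d(s+1)\big)+C_\eta\Theta(s).
\]

\emph{Step 4. Absorption.} Fix $\eta$ with $C\eta^2\le\frac1{10}$. For $\epsilon>0$ let $\Theta_\epsilon=\Theta+\epsilon e^s$. By \eqref{env}, $\Theta_\epsilon(s\pm1)\le e\,\Theta_\epsilon(s)$. By \eqref{rough}, $S=\sup_{s\ge s_0}d/\Theta_\epsilon$ is finite. Since $d/\Theta$ is bounded on $[s_0,s_0+1]$, we get $S\le\frac e5S+C$ with $C$ independent of $\epsilon$. Letting $\epsilon\to0$ proves \eqref{en}.
\end{proof}

We pass from averages in time to pointwise bounds by the inequality
\begin{equation}\label{agmon}
\|X\|_{L^\infty}^2\le\|X\|_{L^2}^2+2\|X\|_{L^2}\|X_s\|_{L^2}\qquad\text{on }(s,s+1).
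\end{equation}

\begin{lemma}[Pointwise relations]
Uniformly in $0<h\le1$ and $s\ge s_0+1$,
\begin{gather}
B_h=bF(b/4h)+O(\sqrt h\,\Theta),\label{pB}\\
E=2\tau b-\int_s^\infty e^{s-s'}b(s')\,ds'+O(\Theta^{9/8}).\label{pE}
\end{gather}
\end{lemma}

\begin{proof}
Let $X=B_h-bF(b/4h)$. By \eqref{B1}, \eqref{B2} and \eqref{en}, we have $\|X\|_{L^2}\lesssim h\Theta$ and $\|X_s\|_{L^2}\lesssim\Theta$. This gives \eqref{pB}.

The quantity differentiated in \eqref{modE} tends to $0$ along any sequence $t\to0$ on which $D$ is bounded. Such a sequence exists by \eqref{en}. We integrate \eqref{modE} up to $t=0$, using \eqref{en} and \eqref{env}. For $X=E-2\tau b+\int_s^\infty e^{s-s'}b\,ds'$ we get
\[
|X|\lesssim\Theta^{3/4}\sqrt D+\Theta^{5/4}.
\]
Thus $\|X\|_{L^2}\lesssim\Theta^{5/4}$, while $\|X_s\|_{L^2}\lesssim\Theta$ by \eqref{B2}. This gives \eqref{pE}.
\end{proof}

\section{Closing the estimates}

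\subsection{Proof of Proposition \ref{main}}
\textbf{Step 1: Positivity excludes fast decay.} We claim that
\begin{equation}\label{low}
e^{\kappa s}B(s)\to\infty .
\end{equation}
Let $q=1+\delta/2$, $\Psi=(z^2e^{-z})^q$ and $\beta=(4-2z)/r$. By Lemma \ref{modes} with $t_1=0$,
\[
\Psi_r=q\beta\Psi,\qquad\mathcal L\Psi=\Big(-\frac q\sigma+q(q-1)\beta^2\Big)\Psi .
\]
At $r=1$ the function $m_t$ is bounded, $u$ is bounded below and $\beta\to-\infty$. So the boundary term in \eqref{dual} is positive for large $s$. For $M=\int u\Psi r\,dr$ we obtain
\[
M_t\ge q\int u\Psi\Big(-\frac1\sigma+(q-1)\beta^2+\frac{4-n}r\beta\Big)r\,dr .
\]
Where $z\le2$ we have $\beta\ge0$, and $(n-4)_+/r\lesssim\sqrt\cD$ by \eqref{CS} and \eqref{Qm}. Where $z\ge2$ we have $\beta\le0$, and
\[
\frac{(4-n)_+}r\le\frac{|k|+|4-m(\sqrt\sigma,t)|}r\lesssim\sqrt\cD+\frac N{\sqrt\sigma}.
\]
Young's inequality gives $M_s\ge-(q+CD+CN^2)M$. By \eqref{en}, $\log M\ge-qs-o(s)$. Since $M\lesssim B$ and $q<\kappa$, \eqref{low} follows.

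\medskip
\textbf{Step 2: Slow variation.} Take $h=(N^*)^{4\delta}$ in \eqref{pB}. Since $B_h\le B$, we get $bF(b/4h)\lesssim N^*$. As $b/h\lesssim(N^*)^{1-4\delta}$, \eqref{F} yields
\begin{equation}\label{bsmall}
b\lesssim\frac{N^*}{|\log N^*|}.
\end{equation}
Our choice of $\delta$ gives $\Theta^{9/8}\le(N^*)^{1+\delta}$. So \eqref{pE} shows that $E=o(N^*)$. Since $B=A-E>0$, it follows that $N=2A+o(N^*)$. By \eqref{modA}, \eqref{en} and \eqref{bsmall},
\begin{equation}\label{osc}
\sup_{|x|\le1}|N(s+x)-N(s)|=o(N^*(s)).
\end{equation}

Let $s'=s'(s)$ attain the maximum defining $N^*(s)$. If $s'$ stayed bounded along a sequence $s\to\infty$, we would have $B\lesssim e^{-\kappa s}$ along it, contrary to \eqref{low}. Hence $s'\to\infty$. By \eqref{env}, $N^*(s')=N(s')$. Then \eqref{osc} gives $N(s'+x)\sim N(s')$ uniformly for $|x|\le1$.

Moving $s'$ towards $s$ by a distance $x\le|s-s'|$ multiplies $\omega(s-s')$ by at least $e^{\delta x}$. Maximality therefore forces $s'-s\to0$. We conclude that $N^*\sim N\sim2A$, and that $A(s+x)\sim A(s)$ uniformly for $|x|\le1$.

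\medskip
\textbf{Step 3: Matching.} Enlarge $s_0$ so that $A$ is positive and small on $[s_0,\infty)$, and put
\[
L=\log(1/A),\qquad\varepsilon=b/\bar b-1 .
\]
Then $\bar b\sim A/L$, and $\varepsilon$ is bounded by \eqref{bsmall}. By Step 2, $L=o(s)$, and each of $A$, $L$, $\bar b$ changes by a factor at most $Ce^{|s-s'|/16}$ between $s$ and $s'$. From \eqref{modA}, \eqref{en} and \eqref{bsmall},
\begin{equation}\label{dini}
\Big|\frac{\bar b(s')}{\bar b(s)}-1\Big|\lesssim\frac{|s-s'|}{L}+A^\delta\qquad\text{for }|s-s'|\le1 .
\end{equation}

Let $h_0=A(s)^{8\delta}$. We use \eqref{pB} at $h=h_0$ and integrate \eqref{B3} over $(h_0,1)$. The errors are
\[
\sqrt{h_0}\,\Theta+b\sqrt{b/h_0}+\sigma+h_0^{-3/2}\Theta^{5/4}\lesssim A^{1+\delta}.
\]
Therefore
\begin{equation}\label{match}
B=b\Big(\log\frac{4h_0}b-\gamma-1\Big)+\int_0^{\xi_0}\cK(\xi)\,b(s_\xi)\,d\xi+O(A^{1+\delta}),
\end{equation}
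where
\[
\cK(\xi)=\int_{h_0}^1\frac{2h(1+\xi)}{(h+\xi)^3}\,dh\le\frac1{\xi(1+\xi)},\qquad
\int_0^\infty\cK\,d\xi=\log\frac1{h_0}+1-h_0 .
\]
By \eqref{dini} for $\xi\le1$ and dominated convergence for $\xi\ge1$,
\[
\int_0^{\xi_0}\cK(\xi)\frac{\bar b(s_\xi)}{\bar b(s)}\,d\xi=\log\frac1{h_0}+1+o(1).
\]
Similarly $\int_s^\infty e^{s-s'}\bar b(s')\,ds'\sim\bar b(s)$.

Now add \eqref{match} and \eqref{pE}, substitute $b=\bar b(1+\varepsilon)$ and divide by $\bar b(s)$. The left side is $A/\bar b$. The terms on the right which do not contain $\varepsilon$ sum to $\log(4/\bar b)+2\tau-1-\gamma+o(1)$. By \eqref{bbar} they cancel the left side. Since $(1+\varepsilon)\log(1+\varepsilon)=O(|\varepsilon|)$, we are left with
\begin{equation}\label{epsi}
\begin{aligned}
\Big(\log\frac{h_0}{\bar b}-C\Big)|\varepsilon(s)|\le{}&\int_0^{\xi_0}\cK(\xi)\frac{\bar b(s_\xi)}{\bar b(s)}|\varepsilon(s_\xi)|\,d\xi\\
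&+\int_s^\infty e^{s-s'}\frac{\bar b(s')}{\bar b(s)}|\varepsilon(s')|\,ds'+o(1).
\end{aligned}
\end{equation}
The factor on the left is $(1-8\delta+o(1))L$. Define
\[
\varepsilon^*(s)=\sup_{s'\ge s_0}L(s')|\varepsilon(s')|\,e^{-|s-s'|/4}<\infty .
\]
Since $\int\cK\le8\delta L+1$, the range $\xi\le1$ contributes at most $(16\delta+o(1))\varepsilon^*(s)$ to \eqref{epsi}. The other integrals contribute $O(\varepsilon^*(s)/L)$. Hence
\[
L|\varepsilon|\le\tfrac12\varepsilon^*+\varrho
\]
for some bounded function $\varrho\ge0$ which tends to $0$. Apply to both sides the weighted supremum which defines $\varepsilon^*$. It leaves $\varepsilon^*$ unchanged and turns $\varrho$ into another function which tends to $0$. So $\varepsilon^*\le\frac12\varepsilon^*+o(1)$, and $L\varepsilon\to0$. This proves Proposition \ref{main}.\qed

\subsection{Proof of Theorem \ref{th}}
Statement \eqref{th1} follows from Lemma \ref{int} and Proposition \ref{quant}, with $u^*=u(\cdot,0)$.

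\medskip
\textbf{Step 1: The rate.} Let $\Lambda=\log(4/\bar b)+2\tau-2-\gamma$, so that $\Lambda\sim L$. Differentiating \eqref{bbar} gives $A_s=-\bar b\Lambda\Lambda_s$. By \eqref{modA} and Proposition \ref{main},
\[
\Lambda\Lambda_s=1+o(1/\Lambda)+O(\cR/\bar b).
\]
With \eqref{en} this gives $\Lambda(s+1)^2-\Lambda(s)^2=2+o(1/\Lambda(s))$. Summing once shows that $\Lambda^2\sim2s$. Summing again with this information gives $\Lambda^2=2s+o(\sqrt s)$, that is, $\Lambda=\sqrt{2s}+o(1)$. Therefore
\begin{equation}\label{law}
b\sim4e^{2\tau-2-\gamma}e^{-\sqrt{2s}},\qquad A\sim\sqrt{2s}\;b .
\end{equation}
In particular $\lambda=\sqrt{\sigma b}\sim\lambda_*$.

\medskip
\textbf{Step 2: The profile.} For $\varphi\in C_c^\infty(0,\infty)$ let
\[
X=\sigma^{-1/2}\int(m-m_\lambda)\,\varphi(r/\lambda)\,dr .
\]
By \eqref{prof}, $|X|\lesssim\Theta\sqrt D$. By \eqref{CS} and \eqref{lam2}, $|X_s|\lesssim\sqrt D$. Hence \eqref{en} and \eqref{agmon} give $|X|\lesssim\Theta=o(\sqrt b)$. Thus $m(\lambda r,t)\to m_1(r)$ in distributions, and so pointwise by monotonicity.

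Since $m_1(0)=0$, Lemma \ref{conc} now shows that $\ell\gtrsim\lambda_*$ at record times. As $\lambda_*$ decreases, the same holds at all times near $0$. So $\lambda_*^2u(\lambda_*x,t)$ is bounded and locally equicontinuous, and it converges locally uniformly to $\mathcal U$. The bound $r^2u\lesssim1$ makes the convergence uniform, which is \eqref{th3}.

\medskip
\textbf{Step 3: The remaining mass.} By \eqref{law}, $N^*(s')\lesssim A(s)$ for all $s'\ge s$. So in the proof of Lemma \ref{outer} we may use the barrier $CA(s)(1+e^{\kappa s}\Phi)$ up to $t=0$. Together with \eqref{o1} for $y\le y_0$, this shows that the functions
\[
g_s(r,t)=\frac{m(e^{-s/2}r,e^{-s}t)-4}{A(s)}
\]
are locally bounded on $(0,\infty)\times(-\infty,0]$, uniformly as $s\to\infty$. By \eqref{int1} they are precompact in $C^\infty_{loc}$.

Let $g$ be a limit. Formula \eqref{B3} with $h=1$ gives $\int uz^2e^{-z}r\,dr=o(A)$. Hence $g_r=0$, and $g$ is constant by \eqref{meq}. An integration by parts gives
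\[
A=\int_0^{1/(4\sigma)}(m-4)\,ze^{-z}\,dz+O(e^{-c/\sigma}).
\]
By \eqref{o1} and dominated convergence, the constant is $1$. Thus $m(r,0)-4\sim A(2|\log r|)$ as $r\to0$. Since $\int_{B_r}u^*=2\pi(m(r,0)-4)$, \eqref{law} gives \eqref{th4}.\qed

\appendix
\section{Coercivity estimates}

Both lemmas concern a fixed time.

\begin{lemma}[The temperature controls the profile]\label{coer}
Let $m(\rho)>3$, let $\lambda$ be given by \eqref{lam}, and let $|P|\le\Pi$ on $(0,\rho]$. Then $|m-m_\lambda|+|U-U_\lambda|\lesssim\Pi$ on $(0,\rho]$.
\end{lemma}

\begin{proof}
Since $U-U_\lambda=P+Q(m)-Q(m_\lambda)$, it suffices to bound $f=m-m_\lambda$. As $m$ is bounded, we may assume that $\Pi$ is small. For $1\le\mu\le3$,
\[
\frac{d\log\mathsf r}{d\mu}=\frac1{Q(\mu)+P}=\frac1{Q(\mu)}+O(\Pi).
\]
Hence $\mathsf r(\mu)=\mathsf r(2)\sqrt{\mu/(4-\mu)}\,(1+O(\Pi))$ and $\lambda=\mathsf r(2)(1+O(\Pi))$. So $f=O(\Pi)$ on $[\mathsf r(1),\mathsf r(3)]$. Moreover
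\[
rf_r=\Big(2-\frac{m+m_\lambda}2\Big)f+P .
\]
The coefficient of $f$ is at least $\frac12$ for $r\le\mathsf r(1)$ and at most $-\frac12$ for $r\ge\mathsf r(3)$. We conclude by integrating inwards from $\mathsf r(1)$ and outwards from $\mathsf r(3)$.
\end{proof}

\begin{lemma}[Bounds on the free energy]
We have
\begin{equation}\label{A2}
\cE_1\ge-C+\int\Big(\frac12Q(m)_+-\frac32Q(m)_-\Big)\frac{dr}r .
\end{equation}
If $|P|\le\Pi$ on $(0,\rho]$, then
\begin{equation}\label{A3}
\Big|\cE_\rho-\int_0^{m(\rho)}\log|Q(\mu)|\,d\mu\Big|\lesssim\Pi\log\Big(2+\frac1\Pi\Big)+\int_0^\rho\big(|P|+k^2\big)\frac{dr}r .
\end{equation}
\end{lemma}

\begin{proof}
Recall that $U\,dr/r=dm$, that $m$ is bounded, and that the zeros of $Q$ are simple. Convexity gives $U\log U-U\ge U\log p-p$ for $p>0$. The choice $p=|Q(m)|/2$ proves \eqref{A2}.

The difference in \eqref{A3} equals
\[
\int_0^\rho\Big(U\log\frac U{|Q(m)|}-P+\frac{k^2}2\Big)\frac{dr}r .
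\]
We have
\[
-|P|\le U-|Q(m)|\le U\log\frac U{|Q(m)|}\le U\log\Big(1+\frac\Pi{|Q(m)|}\Big).
\]
Finally $\int_0^{m(\rho)}\log(1+\Pi/|Q(\mu)|)\,d\mu\lesssim\Pi\log(2+1/\Pi)$.
\end{proof}

\section{Interior estimates}

We use the standard interior $W^{2,1}_p$, H\"older and Schauder estimates for linear parabolic equations \cite[Chapters III and IV]{LSU}.

\begin{proof}[Proof of Lemma \ref{int}]
Let $(\tilde m,\tilde n,\tilde v)=e^{\alpha t/\tau}(m,n,v)$ and
\[
Z=\frac1{r^2}\int_0^r(\tilde v+a\log r')\,r'dr' .
\]
We regard $Z$ as a radial function on $\RR^4$, with Laplacian $\Delta_4$. By \eqref{meq},
\begin{equation}\label{Zeq}
\tau Z_t-\Delta_4Z=\frac{\tilde m-a}{r^2},\qquad\tilde n-a=-r^2\Delta_4Z .
\end{equation}
For $t<0$ the function $Z-\frac a2\log r$ is smooth, so the first equation holds in distributions across the origin. Equations \eqref{Zeq} and the equation for $m$ in \eqref{meq} are invariant under parabolic scaling.

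\emph{Step 1. Regularity on an annulus.} On an annular cylinder of unit size, a bound on the oscillation of $Z$ gives interior bounds on all derivatives of $m$ and $n$. Indeed, $m$ is bounded, so the $W^{2,1}_p$ estimate for \eqref{Zeq} bounds $n$ in $L^p$ for every $p<\infty$. The same estimate for \eqref{meq} then bounds $m$ in $W^{2,1}_p$. So $m$ is H\"older continuous, and we apply Schauder estimates to the two equations in turn.

By \eqref{L1}, $|Z|\lesssim r^{-2}$. Hence the solution is smooth up to $t=0$ on every compact annulus of the original disc. There $u(\cdot,0)>0$ by the strong maximum principle.

\emph{Step 2. Oscillation at scale $r$.} On $\{r<50,\ -2500<t<0\}$ write $Z=Z_1+Z_2$, where $Z_1$ is the heat potential of the source in \eqref{Zeq} restricted to this cylinder. Then $Z_2$ solves the homogeneous equation and is bounded in $L^1$. So its derivatives are bounded in the interior.

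Fix $(r,t)$ and let $\Omega=[r/4,4r]\times[t-4r^2,t]$. Define $\tilde S$ like $S_a$, with $\tilde m$ in place of $m$. Then $\tilde S(\rho)\le S_a(\rho,t)+C\rho(|t|+\rho^2)$. On the cylinder $\mathcal C_\rho=\{r'\le\rho,\ t-\rho^2\le t'\le t\}$ the source is at most $\tilde S(\rho)r'^{-3}$ in absolute value.

The Newtonian potential of $r^{-3}$ in $\RR^4$ is $r^{-1}$. So the part of the source in $\mathcal C_{8r}$ contributes $O(\tilde S(8r)/r)$ to $Z_1$ on $\Omega$. For a source point in $\mathcal C_\rho\setminus\mathcal C_{\rho/2}$ with $\rho\ge16r$, the heat kernel oscillates over $\Omega$ by $O(r\rho^{-5})$. The source has integral $O(\rho^3\tilde S(\rho))$ over this set. Summing over dyadic $\rho$ gives
\[
\operatorname*{osc}_\Omega Z\lesssim r+|t|+r\int_r^2S_a(\rho,t)\frac{d\rho}{\rho^3}.
\]

\emph{Step 3. Conclusion.} Since $S_a(\rho,t)\lesssim\rho$, this oscillation is bounded. The same argument applies on the larger range $r\le8$, $t\ge-100$. Step 1 and scaling give $|\partial m|+|\partial n|\lesssim1$ there. Now $m-a$ solves a linear equation with smooth coefficients, which gives \eqref{int1}. Schauder estimates for \eqref{Zeq}, with Step 2 and \eqref{int1}, give \eqref{int2}. The bound on $v$ follows from $|rv_r|\lesssim1$ and \eqref{L1}.
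\end{proof}

\begin{proof}[Proof of Lemma \ref{conc}]
On $B_1\times(-1,0)$, write $\tilde v$ as the planar heat potential of $e^{\alpha t/\tau}u$ plus a solution of the homogeneous equation which is bounded in $L^1$. Let $\ell=\ell(t)$. Up to time $t$ we have $u\le\ell^{-2}$ and $\|u\|_{L^1}\lesssim1$. So on $B_{1/2}\times[-\frac12,t]$,
\[
|\nabla v|\lesssim1+\int_0^\infty\min\big(\xi^{-1/2}\ell^{-2},\xi^{-3/2}\big)\,d\xi\lesssim\ell^{-1}.
\]
After rescaling by $\ell$, the density is a bounded solution of a divergence form equation with bounded drift. It is therefore uniformly H\"older continuous. At a record time it takes the value $1$ at some point, which stays bounded because $r^2u\lesssim1$. This gives the lower bound on the mass.
\end{proof}

\end{document}
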